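\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stationary Gravity Waves]{Stationary Gravity Water Waves with Localized Vorticity in Finite Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known constructions of stationary solitary water waves with localized vorticity depend on surface tension, and Ehrnstr\"om, Walsh and Zeng raised the problem of doing without it. We construct stationary pure-gravity waves in two-dimensional water of finite depth which is at rest at infinity. They are smooth, they have finite energy and compactly supported vorticity, and their surfaces are exponentially decaying depressions with no axis of symmetry. Without surface tension, the linearized Bernoulli condition resonates at a wavenumber that grows exponentially along the surface. We remove the resulting obstruction with two very weak vortex dipoles, which stay in equilibrium at a depth equal to the reciprocal of the resonant wavenumber.
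\end{abstract}
\keywords{Water waves, stationary waves, localized vorticity, free boundary problems}
\subjclass[2020]{Primary 76B15; Secondary 35R35, 76B47, 76B25}
\maketitle

\section{Introduction}

The solitary waves of the classical theory all move. An irrotational flow of finite energy that is independent of time, in a layer of finite depth, is at rest. With vorticity the situation may be different, since the low pressure above an eddy can hold down a part of the surface. It is natural to ask whether the Euler equations have exact solutions of this kind, in which a localized eddy supports a motionless depression in otherwise still water.

Ehrnstr\"om, Walsh and Zeng \cite{EWZ} proved that they do when the surface tension is positive. At the end of \cite[\S1.3]{EWZ} they point to gravity waves carrying such a concentrated vortex as an interesting and difficult problem, because surface tension is what makes their linearized Bernoulli condition invertible. The later constructions of stationary waves with localized vorticity require either surface tension or a background current that fills the whole layer.

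In this paper we construct stationary waves with smooth localized vorticity and finite energy under gravity alone. As far as we know, they are the first such solutions with a non-flat surface. Our vorticity has compact support and is concentrated in finitely many cores. We do not prescribe the particular vorticity functions used in \cite{EWZ}.

\subsection*{Formulation of the water-wave problem}
The fluid has density one and occupies
\[
\Omega=\{(X,Y)\in\R^2:\ -\pi<Y<\eta(X)\}.
\]
Any other undisturbed depth reduces to $\pi$ by scaling. The velocity $\mathbf u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
(\mathbf u\cdot\nabla)\mathbf u+\nabla P+g\boldsymbol e_2=0,\qquad \nabla\cdot\mathbf u=0\quad\text{in }\Omega,
\end{equation}
where $g>0$ and $\boldsymbol e_2=(0,1)$. With $\boldsymbol n$ the outer normal, the boundary conditions in the absence of surface tension are
\begin{equation}\label{bc}
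\mathbf u\cdot\boldsymbol n=0\quad\text{on }\partial\Omega,\qquad P=0\quad\text{on }Y=\eta(X).
\end{equation}
By a \emph{stationary solitary wave} we mean a solution of \eqref{euler}--\eqref{bc} with $\eta\not\equiv0$, $\eta(\pm\infty)=0$ and finite energy,
\[
\frac12\int_\Omega|\mathbf u|^2+\frac g2\int_\R\eta^2<\infty .
\]
In particular there is no current at infinity. We write $\omega=\partial_Xu_2-\partial_Yu_1$ for the vorticity. The condition $\eta\not\equiv0$ excludes eddies whose velocity vanishes outside a submerged disc and which leave the surface flat, such as those in \cite{Con}.

\subsection*{Background and related work}
Irrotational solitary gravity waves were constructed in \cite{FH,Beale,AT}, and solitary waves on shear flows in \cite{Hur,GW,Wh}. These waves are supercritical, that is, faster than all linear waves. Kozlov, Lokharu and Wheeler \cite{KLW} showed that subcritical solitary waves do not exist for unidirectional flows. We refer to \cite{Survey} for a survey.

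Shatah, Walsh and Zeng \cite{SWZ} constructed traveling capillary-gravity waves with compactly supported vorticity in deep water. Varholm \cite{Var} treated point vortices in finite depth. For further results with surface tension, see \cite{CWW,DZ,SWZh}. Without surface tension, Chen, Varholm, Walsh and Wheeler \cite{CVWW} obtained solitary waves carrying a point vortex or a hollow vortex. Their speeds are supercritical, so that the linearized problem is invertible at the uniform flow.

The stationary waves of \cite{EWZ} have been extended to several spikes by Fan, Wang and Zheng \cite{FWZ} and continued globally in \cite{Glob}, always with positive surface tension. Wang, Yan and Zhou \cite{WYZ} constructed asymmetric periodic stationary waves with concentrated vortices. They cover the pure-gravity case by adding a flow of nonzero constant vorticity. This flow gives the surface a speed bounded away from zero, and it is not available for waves of finite energy.

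Our waves belong to the regime of low Froude number. For a stream with nonzero speed, formal asymptotics in this regime predict an exponentially small train of short waves \cite{Og,CV}. They also predict that the trains produced by two sources can cancel, as for hulls with several corners \cite{TC} or for vortices held at fixed positions \cite{ST}. We use the same interference principle, but our vortices are free and we need no exponential asymptotics.

\subsection*{Main result}
We prove the following theorem.

\begin{theorem}\label{main}
For every $g>0$ there are a sequence of positive numbers $\ep\to0$ and corresponding stationary solitary waves $(\mathbf u,P,\eta)$ with the following properties.
\begin{enumerate}
\item[(i)] $\eta\in C^\infty(\R)$, $\mathbf u\in C^\infty(\overline\Omega)$ and $\omega\in C_c^\infty(\Omega)$. Moreover $\eta<0$, and $|\eta|+|\eta'|+|\mathbf u|^2=O(e^{-2|X|})$ as $|X|\to\infty$.
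\item[(ii)] There is no $X_*\in\R$ such that $\eta(X_*+X)=\eta(X_*-X)$ for all $X$.
\item[(iii)] As $\ep\to0$,
\[
\frac{\eta}{\ep}\to-\frac{\sech^2X}{8\pi^2}\ \text{ uniformly},\qquad
\frac{\omega}{\sqrt{g\ep}}\rightharpoonup-\delta_{(0,-\pi/2)}\ \text{ as measures}.
\]
\end{enumerate}
\end{theorem}

By (iii), the waves concentrate at a single vortex at mid-depth. We deduce Theorem~\ref{main} from Theorem~\ref{general} below, which applies to a general class of vortex equilibria and also gives waves that are asymmetric at leading order.

The difficulty can be described as follows. Let $\sqrt{g\ep}\,W_0(x)$ be the surface speed of a vortex equilibrium under a rigid lid. The principal part of the linearized Bernoulli condition is
\begin{equation}\label{model}
|\partial_x|-\frac1{\ep W_0(x)^2}.
\end{equation}
Its symbol vanishes at the wavenumber $k(x)=1/(\ep W_0(x)^2)$. Since the water is at rest at infinity, $k(x)$ grows like $e^{2|x|}/\ep$. The homogeneous solutions oscillate more and more rapidly and do not decay. A decaying solution therefore exists only if one complex number, which we call the radiation coefficient, vanishes. Moreover, the conformal map is nonlocal, so even a small local correction changes $k(x)$ by an unbounded amount at infinity.

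We deal with the second point by splitting the nonlocal operator into a part of finite range and a smoothing part. The smoothing part is frozen, and is recovered at the end by the Schauder theorem. For the first point, we observe that near each nondegenerate extremum of $W_0$ the speed of the fluid has a saddle point at depth approximately $1/k(x)$. A small vortex dipole can stay there, swimming against the local current. At this depth it excites the resonant wave with an efficiency that is a power of $\ep$, whereas the contribution of the main flow is smaller than every power of $\ep$. Two dipoles, with suitable relative strength and phase, then make the radiation coefficient vanish exactly.

The paper is organized as follows. Section~2 reformulates the problem and describes the unknowns. Section~3 constructs and estimates an approximate surface. Section~4 treats the linearized operator, and Section~5 carries out the reduction. In Section~6 we solve the reduced equations and prove the theorems. Appendix~A constructs the smooth vortex cores, and Appendix~B verifies our hypotheses for configurations of three vortices.

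\section{Outline of the construction}

Write $\mathbf u=\nabla^\perp\Psi=(-\Psi_Y,\Psi_X)$, so that $\omega=\Delta\Psi$. It suffices to solve
\begin{equation}\label{stream}
\nabla^\perp\Psi\cdot\nabla\Delta\Psi=0\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on }\partial\Omega,\qquad \tfrac12|\nabla\Psi|^2+g\eta=0\ \text{ on }Y=\eta(X).
\end{equation}
Indeed, the first equation determines $P$ up to a constant. The quantity $P+\frac12|\mathbf u|^2+gY$ is constant on the surface, and we normalize it to be zero there.

\subsection{The flow under a rigid lid}
Let $D=\{\zeta=x+iy:-\pi<y<0\}$. The Dirichlet Green's function of $-\Delta$ in $D$ is
\begin{equation}\label{green}
G(\zeta,\zeta')=\frac1{4\pi}\log\frac{\cosh(x-x')-\cos(y+y')}{\cosh(x-x')-\cos(y-y')}.
\end{equation}
The complex velocity of a stream function $\psi$ is $W=-2i\partial_\zeta\psi$. For $\psi=G(\cdot,p)$ with $p=a-id$, it equals
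\begin{equation}\label{Q}
Q(\zeta,p)=\frac i{4\pi}\Bigl(\coth\frac{\zeta-p}2-\coth\frac{\zeta-\bar p}2\Bigr)=\frac{\sin d}{2\pi(\cosh(\zeta-a)-\cos d)}.
\end{equation}
Thus positive strength means clockwise rotation.

Fix nonzero strengths $\gamma_1,\dots,\gamma_M$. For distinct points $p=(p_1,\dots,p_M)\in D^M$ with depths $d_j=-\im p_j$, put
\[
W_p(\zeta)=\sum_j\gamma_jQ(\zeta,p_j),\qquad
\cK(p)=\sum_{j<l}\gamma_j\gamma_lG(p_j,p_l)+\sum_j\frac{\gamma_j^2}{4\pi}\log\sin d_j .
\]
Here $\cK$ is the Kirchhoff-Routh function. Near $p_j$ we have $W_p=\frac{i\gamma_j}{2\pi(\zeta-p_j)}+F_j(p)+O(\zeta-p_j)$, where
\begin{equation}\label{FK}
F_j(p)=\frac{\gamma_j}{4\pi}\cot d_j+\sum_{l\ne j}\gamma_lQ(p_j,p_l),\qquad
\gamma_jF_j=-\bigl(\partial_{\im p_j}+i\partial_{\re p_j}\bigr)\cK .
\end{equation}
The function $\cK$ is invariant under horizontal translations. We denote by $\nabla'$ the gradient in all the variables except $\re p_1$. A configuration $(\gamma,p^0)$, with $W_0:=W_{p^0}$, is called \emph{admissible} if
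\begin{enumerate}
\item[(A1)] $\nabla\cK(p^0)=0$ and $(\nabla')^2\cK(p^0)$ is invertible;
\item[(A2)] $\inf_{x\in\R}W_0(x)\cosh x>0$;
\item[(A3)] $W_0|_\R$ has two nondegenerate critical points $x_1<x_2$.
\end{enumerate}

\begin{theorem}\label{general}
Let $(\gamma,p^0)$ be admissible and let $N\ge4$ be an integer. For a sequence $\ep\to0$ there are stationary solitary waves which satisfy Theorem~\ref{main}\,(i) and
\begin{equation}\label{profile}
\eta(X)=-\frac\ep2W_0(X)^2\bigl(1+O(\ep)\bigr)\quad\text{uniformly in }X\in\R .
\end{equation}
The vorticity is supported in $M+4$ disjoint cores and has one sign in each. For $j\le M$, the $j$-th core lies within $O(\ep)$ of $p_j^0$ and carries the circulation $-\sqrt{g\ep}\,\gamma_j$. The other four cores form two dipoles within $O(\ep)$ of $(x_1,0)$ and $(x_2,0)$, and their circulations are $O(\sqrt{g\ep}\,\ep^N)$.
\end{theorem}

\subsection{The equation on the free surface}
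We look for $\Omega$ as the image of $D$ under a conformal map $Z$ with $Z'=e^\Lambda$, where $\Lambda$ is real on the bed. For real $\theta\in H^1(\R)\cap L^1(\R)$, define
\begin{equation}\label{Lam}
\Lambda[\theta](\zeta)=\frac1{2\pi}\int_\R\coth\frac{\zeta-x'}2\,\theta(x')\,dx',\qquad \zeta\in D,
\end{equation}
and let $T\theta(x)$ be the principal value of this integral at $\zeta=x\in\R$.

\begin{lemma}\label{lem:Lam}
The function $\Lambda[\theta]$ is holomorphic in $D$ and continuous on $\overline D$. It is real on $y=-\pi$ and equals $T\theta+i\theta$ on $y=0$. Moreover,
\[
|\Lambda[\theta]|\le C(\|\theta\|_{H^1}+\|\theta\|_{L^1}),\qquad |\Lambda[\theta]'(\zeta)|\le C|y|^{-2}\|\theta\|_{L^1}.
\]
If also $\theta'\in H^1\cap L^1$, then $\Lambda[\theta]'=\Lambda[\theta']$.
\end{lemma}

\begin{proof}
The kernel is $1/(\pi(\zeta-x'))$ plus a bounded smooth function, and it is real on $y=-\pi$. Since $H^1\subset C^{1/2}$, the boundary values and the first bound follow from the Plemelj--Privalov theorem for $|x'-x|\le1$ and from the $L^1$ norm elsewhere. The second bound follows from $|\sinh\frac{\zeta-x'}2|\ge|\sin\frac y2|$, and the last assertion from an integration by parts.
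\end{proof}

Set $\Psi\circ Z=\sqrt{g\ep}\,\psi$, $W=-2i\partial_\zeta\psi$ and $\tau=T\theta$. If $\psi=0$ on $\partial D$, then $W$ is real there. On $y=0$ the height $Y=\im Z$ satisfies $Y'=e^\tau\sin\theta$, and the Bernoulli condition reads
\begin{equation}\label{bern}
\ep W^2e^{-2\tau}+2Y=0 .
\end{equation}
When $W>0$, differentiation gives an equation of Levi-Civita and Nekrasov type (see \cite{Survey}),
\begin{equation}\label{nek}
\tau'-\frac{W'}W-\frac{e^{3\tau}\sin\theta}{\ep W^2}=0 .
\end{equation}
Its formal solution begins with $\theta=\ep\theta_1$, where $\theta_1=-W_0W_0'$. We put $\Lambda_1=\Lambda[\theta_1]$. By Lemma~\ref{lem:Lam}, all derivatives of $\Lambda_1$ are bounded in $D$.

Fix an even cutoff $\chi_0\in C_c^\infty(-1,1)$ equal to one near $0$. Let $H$ be the convolution with
\[
k_H(x)=\mathrm{p.v.}\,\frac{\chi_0(x)}{2\pi}\coth\frac x2 .
\]
Then $T-H$ is the convolution with a smooth function which is bounded together with all its derivatives.

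\subsection{The dipoles and the parameters}
For $\nu=1,2$ put
\begin{equation}\label{z0}
c_\nu=W_0(x_\nu),\qquad z_\nu^0=\frac{c_\nu\Lambda_1'(x_\nu)}{W_0''(x_\nu)} .
\end{equation}
Since $\im\Lambda_1'(x_\nu)=\theta_1'(x_\nu)=-c_\nu W_0''(x_\nu)$, we have
\begin{equation}\label{depth}
\im z_\nu^0=-c_\nu^2<0 .
\end{equation}
This is the fact that places the dipoles inside the fluid. For a large integer $n$, let
\[
A_0=\int_{x_1}^{x_2}\frac{dx}{W_0^2},\qquad \ep_n=\frac{A_0}{(2n+1)\pi},\qquad \kappa=\ep_n^N .
\]
Let $\cX_n$ be the set of $\bx=(\tilde\theta,p,v_1,v_2,z_1,z_2,s,\ep)$, with $\tilde\theta$ a real function and $v_\nu,z_\nu\in\mathbb C$, such that
\begin{equation}\label{X}
\begin{gathered}
\|\tilde\theta\cosh x\|_{L^2}+\|\tilde\theta'\cosh x\|_{L^2}\le\ep_n^{1/2},\qquad |p-p^0|\le\ep_n^{1/2},\quad \re p_1=\re p_1^0,\\
|v_\nu-c_\nu|\le\tfrac12c_\nu,\qquad |z_\nu-z_\nu^0|\le\tfrac12c_\nu^2,\qquad |s|\le s_0,\qquad \tfrac12\ep_n\le\ep\le2\ep_n .
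\end{gathered}
\end{equation}
The constant $s_0$ depends only on $(\gamma,p^0)$ and is given in \eqref{s0}. With the $L^1$ topology for $\tilde\theta$, the set $\cX_n$ is convex and, by Rellich's theorem, compact.

Given $\bx\in\cX_n$, let $\xi_\nu=\xi_\nu(p)$ be the critical point of $W_p|_\R$ near $x_\nu$. It is continuous in $p$, and $\xi_\nu=x_\nu+O(\ep^{1/2})$. Define
\begin{equation}\label{dip}
\kappa_1=\kappa,\quad \kappa_2=\kappa e^s,\qquad q_\nu=\xi_\nu+\ep z_\nu,\qquad \ell_\nu=\frac{i\kappa_\nu}{2\pi v_\nu},\qquad q_\nu^\pm=q_\nu\pm\frac{\ell_\nu}2 .
\end{equation}
The $\nu$-th dipole consists of vortices of strengths $\pm\kappa_\nu$ at $q_\nu^\pm$. We list all the vortices as $(\gamma_l,p_l)$, $l=1,\dots,M+4$; the symbols $p$ and $W_p$ still refer to the first $M$. For large $n$ the closed discs $\overline{B_{\kappa^2}(p_l)}$ are disjoint and lie in $D$.

We apply Proposition~\ref{prop:core} with $\cX=\cX_n$, $r=\kappa^2$, $\tilde\Lambda=\Lambda[\tilde\theta]$ and a small $\delta=\delta_n\le\kappa^8$. It provides uniformly bounded profiles $\sigma_l\in C_c^\infty(B_2)$ with $\int\sigma_l=1$, which depend continuously on $\bx$. We set
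\begin{equation}\label{psi}
\psi(\zeta)=\sum_{l=1}^{M+4}\gamma_l\int G(\zeta,p_l+\delta t)\sigma_l(t)\,dt,\qquad W=-2i\partial_\zeta\psi,\qquad h=(T-H)\tilde\theta .
\end{equation}
In \eqref{nek} we replace $T\theta$ by $H\theta+h$, and obtain
\begin{equation}\label{F}
\cF(\theta):=(H\theta+h)'-\frac{W'}W-\frac{e^{3(H\theta+h)}\sin\theta}{\ep W^2}=0 .
\end{equation}

In summary, we first solve \eqref{F} for every $\bx$, up to a multiple of the radiation coefficient. We then choose $\bx$ so that $\theta=\tilde\theta$, the radiation coefficient vanishes, and all the vortices are in equilibrium. The parameters $p$, $v_\nu$ and $z_\nu$ take care of the equilibrium, while $s$ and $\ep$ take care of the radiation.

\begin{remark}
The value of $\ep$ is one of the unknowns, which is why we obtain a sequence of amplitudes. Also, the vorticity is a function of $\Psi$ in each core, but this function differs from core to core. We do not know whether there are stationary gravity waves with $\Delta\Psi=f(\Psi)$ throughout $\Omega$ for the nonlinearities $f$ of \cite{EWZ}.
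\end{remark}

\section{Estimates of the approximate solutions}

From now on $n$ is large. All constants and all symbols $O$ and $o$ are uniform in $\bx\in\cX_n$, and $o$ refers to $n\to\infty$. Put
\[
\lambda(x)=\ep^{-1}\cosh^2x .
\]
For a positive weight $w$ on $\R$, we write $a=\cO(w)$ if $a$ is smooth and $|\partial_x^ja|\le C_jw$ for every $j\ge0$. Thus $h=\cO(\ep^{1/2})$ and $W_0=\cO(\sech x)$. Since
\[
Ha(x)=\int k_H(t)\bigl(a(x-t)-a(x)\bigr)\,dt,
\]
the operator $H$ preserves each class $\cO(\lambda^j)$.

We first separate the sharp peaks which the dipoles produce on the surface. Let $D_\nu$ be the part of $W|_\R$ generated by the two cores of the $\nu$-th dipole. Choose disjoint compact intervals $J_\nu$ and cutoffs $\chi_\nu\in C_c^\infty(J_\nu)$ equal to one near $x_\nu$, and put
\[
W_d=\chi_1D_1+\chi_2D_2,\qquad W_s=W|_\R-W_d .
\]

\begin{lemma}\label{lem:W}
We have
\begin{equation}\label{Ws}
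W_s=W_p+\cO(\kappa^2\sech x)=W_0+\cO(\ep^{1/2}\sech x).
\end{equation}
On $J_\nu$,
\begin{equation}\label{Wd}
|\partial_x^jW_d|\le C\kappa^2(\ep+|x-\xi_\nu|)^{-2-j},\qquad j=0,1 .
\end{equation}
Finally, locally uniformly in $t\in\R$,
\begin{equation}\label{Wlim}
\ep^3\kappa_\nu^{-2}W_d'(\xi_\nu+\ep t)=w_\nu'(t)+o(1),\qquad w_\nu(t)=-\frac1{2\pi^2}\re\frac1{v_\nu(t-z_\nu)^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Q}, the gradient of $Q(x,q)$ with respect to $q$ is $\cO(\sech x)$ as long as $q$ is bounded and stays away from $x$. Hence the first $M$ cores contribute $W_p+\cO(\delta\sech x)$, and $(1-\chi_\nu)D_\nu=\cO(\kappa(|\ell_\nu|+\delta)\sech x)$. This proves \eqref{Ws}.

For $\zeta$ and $q$ near $J_\nu$ we can write
\begin{equation}\label{Qloc}
Q(\zeta,q)=\frac i{2\pi}\Bigl(\frac1{\zeta-q}-\frac1{\zeta-\bar q}\Bigr)+Q_1(\zeta,q),
\end{equation}
where $Q_1$ is holomorphic in $\zeta$ and smooth in $q$. Replacing the two cores by points changes $D_\nu$ by $O(\delta\ep^{-3})$ in $C^1(J_\nu)$. Therefore, by \eqref{dip},
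\[
D_\nu(x)=-\frac{\kappa_\nu^2}{2\pi^2}\re\frac1{v_\nu\bigl((x-q_\nu)^2-\ell_\nu^2/4\bigr)}+O(\kappa^2)\quad\text{in }C^1(J_\nu).
\]
By \eqref{depth} and \eqref{X}, $|x-q_\nu|$ is comparable to $\ep+|x-\xi_\nu|$. Also $\ell_\nu=o(\ep)$. This gives \eqref{Wd} and \eqref{Wlim}.
\end{proof}

By (A2), both $W_s$ and $W|_\R$ are comparable to $\sech x$. In particular they are positive. Let $\cF_s$ denote the operator \eqref{F} with $W_s$ in place of $W$. Fix
\begin{equation}\label{m}
B_0=1+3\sup_\R|W_0'/W_0|,\qquad m=B_0+4,
\end{equation}
and an integer $J\ge\max\{2N,m\}$.

\begin{lemma}\label{lem:app}
There is a real function $\theta_s$, depending continuously on $\bx$ in $C^\infty_{\rm loc}(\R)$, such that
\[
\theta_s=\ep\theta_1+\cO(\ep^{1/2}\lambda^{-1}),\qquad \cF_s(\theta_s)=\cO(\lambda^{-J}).
\]
\end{lemma}

\begin{proof}
Write $\cF_s(\theta)=a_0-V_0\theta+\mathcal B(\theta)$, where
\[
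a_0=h'-\frac{W_s'}{W_s},\qquad V_0=\frac{e^{3h}}{\ep W_s^2},\qquad \mathcal B(\theta)=(H\theta)'-V_0\bigl(e^{3H\theta}\sin\theta-\theta\bigr).
\]
Then $a_0=\cO(1)$ and $V_0^{\pm1}=\cO(\lambda^{\pm1})$. The function $(\alpha,\theta)\mapsto e^{3\alpha}\sin\theta-\theta$ vanishes to second order at the origin. Hence, if $\theta$ and $\hat\theta$ are $\cO(\lambda^{-1})$ and $\theta-\hat\theta=\cO(\lambda^{-j})$, then $\mathcal B(\theta)-\mathcal B(\hat\theta)=\cO(\lambda^{-j})$.

Define $\theta^{(0)}=0$ and $\theta^{(j+1)}=V_0^{-1}(a_0+\mathcal B(\theta^{(j)}))$. By induction, $\theta^{(j+1)}-\theta^{(j)}=\cO(\lambda^{-j-1})$, and so
\[
\cF_s(\theta^{(j)})=V_0(\theta^{(j+1)}-\theta^{(j)})=\cO(\lambda^{-j}).
\]
Take $\theta_s=\theta^{(J)}$. Then $\theta_s=V_0^{-1}a_0+\cO(\lambda^{-2})$, and the first estimate follows from \eqref{Ws} and $h=\cO(\ep^{1/2})$. Continuity follows from the finite recursion.
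\end{proof}

\section{The linear problem}

Let $\tau_s=H\theta_s+h$. The linearization of $\cF_s$ at $\theta_s$ is
\[
L\rho=(H\rho)'-V\rho-BH\rho,\qquad V=\frac{e^{3\tau_s}\cos\theta_s}{\ep W_s^2},\qquad B=3V\tan\theta_s .
\]
By Lemmas~\ref{lem:W} and \ref{lem:app},
\begin{equation}\label{VB}
V=\frac{1+\cO(\ep^{1/2})}{\ep W_0^2},\qquad B=-\frac{3W_0'}{W_0}+\cO(\ep^{1/2}),\qquad |B|\le B_0 .
\end{equation}
We work in the space
\[
\cY=L^2(\R,\cosh^{2m}x\,dx),
\]
whose norm is denoted by $\|\cdot\|$. The idea is that $L$ acts on positive frequencies as an ordinary differential operator of first order. In its complex-analytic form this observation goes back to Lewy \cite{Lewy}.

Let $\cS^j$ be the class of integral operators whose kernels $K(x,x')$ are smooth, vanish for $|x-x'|\ge C$, and have all their derivatives bounded by multiples of $\lambda(x)^j$.

\begin{lemma}\label{lem:S}
\begin{enumerate}
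\item[(i)] $H$ is bounded on $L^2(\R,\cosh^ax\,dx)$ for every $a\in\R$, and $1+H^2\in\cS^0$.
\item[(ii)] If $a=\cO(\lambda^j)$, then $[H,a]\in\cS^j$.
\item[(iii)] If $S\in\cS^j$ and $a=\cO(\lambda^{j'})$, then $\partial_xS$, $S\partial_x$ and $HS$ belong to $\cS^j$, while $aS$ and $Sa$ belong to $\cS^{j+j'}$.
\item[(iv)] For $j\ge0$, an operator in $\cS^{-j}$ has norm $O(\ep^j)$ on $\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $k_H$ differs from $\mathrm{p.v.}\,\chi_0(x)/(\pi x)$ by a function in $C_c^\infty$. Its Fourier transform is therefore bounded and equals $-i\,\mathrm{sgn}\,k+O(|k|^{-\infty})$. So $H$ is bounded on $L^2$. It enlarges supports by at most one, and decomposing $\R$ into unit intervals gives the weighted bounds. The kernel of $1+H^2$ has compact support and a rapidly decreasing Fourier transform, so it is smooth. This proves (i).

The kernel of $[H,a]$ is
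\[
-(x-x')k_H(x-x')\int_0^1a'\bigl(x+t(x'-x)\bigr)\,dt,
\]
and $xk_H(x)\in C_c^\infty$. This proves (ii). For (iii), use that $\lambda(x)/\lambda(x')$ is bounded when $|x-x'|\le C$, and integrate by parts in the case of $S\partial_x$. Part (iv) follows from Young's inequality and $\lambda^{-1}\le\ep$.
\end{proof}

Fix $\chi\in C_c^\infty(\R)$ with $\int\chi=1$. For real $\varphi\in\cY$ define
\begin{equation}\label{c}
\Xi(x)=\int_0^x(iV+B),\qquad \fc(\varphi)=\int_\R e^{-\Xi}\varphi\,dx,\qquad \varphi_0=\varphi-\fc(\varphi)\chi e^{\Xi}.
\end{equation}
The number $\fc(\varphi)$ is the \emph{radiation coefficient}. Since $m>B_0$, we have $|\fc(\varphi)|+\|\varphi_0\|\le C\|\varphi\|$. Since $\int e^{-\Xi}\varphi_0=0$, we may define
\begin{equation}\label{u}
u(x)=i\int_{-\infty}^xe^{\Xi(x)-\Xi(x')}\varphi_0(x')\,dx'=-i\int_x^{\infty}e^{\Xi(x)-\Xi(x')}\varphi_0(x')\,dx' .
\end{equation}
Then
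\begin{equation}\label{ode}
-iu'-(V-iB)u=\varphi_0 .
\end{equation}
Using the first formula in \eqref{u} for $x\le0$ and the second for $x\ge0$, we get
\begin{equation}\label{dom}
|u(x)|\cosh^mx\le C\int_\R e^{-4|x-x'|}|\varphi_0(x')|\cosh^mx'\,dx' .
\end{equation}
Young's inequality and \eqref{ode} now give
\begin{equation}\label{ubound}
\|u\|+\|\lambda^{-1}u'\|\le C\|\varphi\| .
\end{equation}
Put $\Pi=\frac12(1+iH)$, so that $2\re\Pi\varphi=\varphi$ for real $\varphi$.

\begin{proposition}\label{prop:lin}
There are linear operators $\cG$ and $\mathcal E$ on the real functions in $\cY$ such that
\begin{equation}\label{param}
L\cG\varphi=\varphi+\mathcal E\varphi-2\re\Pi\bigl(\fc(\varphi)\chi e^\Xi\bigr),\qquad \|\mathcal E\varphi\|\le C\ep\|\varphi\| .
\end{equation}
The function $\rho=\cG\varphi$ satisfies
\begin{gather}
\|\rho\|+\|H\rho\|+\|\lambda^{-1}\rho'\|+\|\lambda^{-1}(H\rho)'\|\le C\|\varphi\|,\label{G1}\\
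|\rho(x)|+|H\rho(x)|\le C\lambda(x)\cosh^{-m}x\,\|\varphi\| .\label{G2}
\end{gather}
For fixed $\varphi$, the quantities $\cG\varphi\in\cY$, $\mathcal E\varphi\in\cY$ and $\fc(\varphi)$ depend continuously on $\bx$.
\end{proposition}

\begin{proof}
We have $H\Pi=-i\Pi+S_0$, with $S_0=\frac i2(1+H^2)\in\cS^0$. Hence, by \eqref{ode},
\[
L\Pi u=-i\Pi u'-(V-iB)\Pi u+(\partial_x-B)S_0u=\Pi\varphi_0+S_1u,
\]
where
\[
S_1=[\Pi,V-iB]+(\partial_x-B)S_0\in\cS^1 .
\]
The error $S_1u$ is smooth, so it can be removed by dividing by $V$. Indeed,
\[
L(V^{-1}S_1u)=-S_1u+S_2u,\qquad S_2=(\partial_x-B)HV^{-1}S_1\in\cS^0 .
\]
We define
\[
\cG\varphi=2\re\bigl(\Pi u+V^{-1}S_1u\bigr),\qquad \mathcal E\varphi=2\re S_2u .
\]
Since $L$ is a real operator, the identity in \eqref{param} follows.

To estimate $\mathcal E$, use \eqref{ode} once more:
\[
S_2u=S_2V^{-1}(-i\partial_x+iB)u-S_2V^{-1}\varphi_0 .
\]
Both operators on the right belong to $\cS^{-1}$. Thus $\|S_2u\|\le C\ep\|\varphi\|$.

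Estimate \eqref{G1} follows from \eqref{ubound}, Lemma~\ref{lem:S} and $V^{-1}S_1\in\cS^0$. The Sobolev inequality on unit intervals then gives \eqref{G2}.

Finally, $V$ and $B$ are continuous in $\bx$ with values in $C^\infty_{\rm loc}$, and they obey the uniform bounds \eqref{VB}. So $\fc(\varphi)$, $\varphi_0$, $u$ and the kernels of $V^{-1}S_1$ and $S_2$ converge pointwise along any convergent sequence in $\cX_n$. Convergence in $\cY$ follows by dominated convergence, using \eqref{dom} and the bounds on the kernels.
\end{proof}

\section{The reduction}

We look for a solution of the form $\theta=\theta_s+\rho$ with $\rho=\cG\varphi$. Write
\begin{equation}\label{expand}
\cF(\theta_s+\rho)=\cF_s(\theta_s)+L\rho+\mathcal N(\rho)+\mathcal D(\rho).
\end{equation}
Here $\mathcal N$ is the Taylor remainder of $\cF_s$, and, with $\tau=H\theta+h$,
\[
\mathcal D(\rho)=-\Bigl(\frac{W'}W-\frac{W_s'}{W_s}\Bigr)-\frac1\ep\Bigl(\frac1{W^2}-\frac1{W_s^2}\Bigr)e^{3\tau}\sin\theta .
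\]
Let $\mathbb B$ be the ball $\|\varphi\|\le\kappa^2\ep_n^{-3}$ of real functions in $\cY$. Since $N\ge4$, its radius is $O(\ep^5)$.

\begin{lemma}\label{lem:NL}
On $\mathbb B$, the maps $\varphi\mapsto\mathcal N(\cG\varphi)$ and $\varphi\mapsto\mathcal D(\cG\varphi)$ have Lipschitz constants $O(\ep^3)$ in $\cY$. Moreover,
\[
\|\cF_s(\theta_s)\|\le C\kappa^2,\qquad \Bigl\|\frac{W_d'}{W_s}\Bigr\|\le C\kappa^2\ep^{-5/2},\qquad \Bigl\|\mathcal D(\cG\varphi)+\frac{W_d'}{W_s}\Bigr\|\le C\kappa^2\ep^{-3/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{G2} and $m\ge4$, every $\rho\in\cG\mathbb B$ satisfies
\begin{equation}\label{small}
\lambda(|\rho|+|H\rho|)\le C\ep^{-2}\|\varphi\|\le C\ep^3 .
\end{equation}
The term $\mathcal N$ is $(\ep W_s^2)^{-1}$ times a smooth function of $(\tau_s,\theta_s,H\rho,\rho)$ which vanishes to second order in the last two variables. With \eqref{small} and \eqref{G1}, this gives its Lipschitz constant.

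The term $\mathcal D$ is supported in $J_1\cup J_2$. Its Lipschitz constant is at most $C\ep^{-1}\sup|W_d|\le C\kappa^2\ep^{-3}$. On its support $|\theta|\le C\ep$, and therefore
\[
|\mathcal D+W_d'/W_s|\le C|W_d|(1+|W_d'|).
\]
By \eqref{Wd}, we have $\sup|W_d|\le C\kappa^2\ep^{-2}$, $\|W_d\|\le C\kappa^2\ep^{-3/2}$ and $\|W_d'\|\le C\kappa^2\ep^{-5/2}$. The last two estimates of the lemma follow. The first follows from Lemma~\ref{lem:app} and the choice of $J$.
\end{proof}

\begin{proposition}\label{prop:red}
For every $\bx\in\cX_n$ there is $\varphi\in\mathbb B$, depending continuously on $\bx$, such that $\theta=\theta_s+\cG\varphi$ satisfies
\begin{equation}\label{red}
\cF(\theta)=-2\re\Pi\bigl(\fc(\varphi)\chi e^\Xi\bigr),\qquad \Bigl\|\varphi-\frac{W_d'}{W_s}\Bigr\|\le C\kappa^2\ep^{-3/2}.
\end{equation}
The map $\bx\mapsto\theta\in L^1$ is continuous, and
\begin{equation}\label{thetab}
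|\theta|+|H\theta|\le C\ep\sech^2x,\qquad \|\theta\cosh x\|_{L^2}+\|\theta'\cosh x\|_{L^2}\le C\ep .
\end{equation}
The function $\Lambda=\Lambda[\theta]$ satisfies $|\Lambda|\le C\ep$ in $D$, and for every fixed $c>0$,
\begin{equation}\label{Lamp}
\Lambda'(\zeta)=\ep\Lambda_1'(\zeta)+O(\ep^{3/2})\qquad\text{if }\im\zeta\le-c\ep .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{param} and \eqref{expand}, the equation in \eqref{red} holds if
\[
\varphi=\mathcal T\varphi:=-\cF_s(\theta_s)-\mathcal E\varphi-\mathcal N(\cG\varphi)-\mathcal D(\cG\varphi).
\]
By Lemma~\ref{lem:NL}, the map $\mathcal T$ has Lipschitz constant $O(\ep)$ on $\mathbb B$, and
\[
\|\mathcal T\varphi-W_d'/W_s\|\le C\kappa^2\ep^{-3/2}+C\ep\|\varphi\| .
\]
So $\mathcal T$ is a contraction of $\mathbb B$. Its fixed point satisfies $\|\varphi\|\le C\kappa^2\ep^{-5/2}$, and the estimate in \eqref{red} follows.

For fixed $\varphi$, the function $\mathcal T\varphi\in\cY$ is continuous in $\bx$, by Proposition~\ref{prop:lin}, \eqref{small} and dominated convergence. As the contraction is uniform, the fixed point is continuous in $\bx$. Hence so is $\theta\in L^1$.

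The bounds \eqref{thetab} follow from Lemma~\ref{lem:app}, \eqref{G1} and \eqref{small}. Lemma~\ref{lem:Lam} then bounds $\Lambda$. It also gives
\[
\Lambda[\theta_s-\ep\theta_1]'=\Lambda[\theta_s'-\ep\theta_1']=O(\ep^{3/2}),\qquad
|\Lambda[\cG\varphi]'(\zeta)|\le C\ep^{-2}\|\varphi\|\le C\ep^3
\]
for $\im\zeta\le-c\ep$. This proves \eqref{Lamp}.
\end{proof}

\section{Existence of solutions}

For $\bx\in\cX_n$, let $\theta$, $\Lambda$ and $\fc=\fc(\varphi)$ be given by Proposition~\ref{prop:red}. The force on the $l$-th core is measured by
\begin{equation}\label{E}
I_l=\oint_{|\zeta-p_l|=\kappa^2}W^2e^{-\Lambda}\,d\zeta,\qquad E_l=-\frac{e^{\Lambda(p_l)}}{2\gamma_l}I_l .
\end{equation}
These quantities are continuous in $\bx$. As in \cite{WYZ}, the invariance under horizontal translations allows us to leave out one real equation and to recover it afterwards.

\begin{theorem}\label{th:fix}
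For all large $n$ there is $\bx\in\cX_n$ such that
\[
\theta=\tilde\theta,\qquad \fc=0,\qquad \re E_1=0,\qquad E_l=0\ \ (l\ge2),
\]
and $p=p^0+O(\ep)$.
\end{theorem}

For the proof we need the leading terms of $\fc$ and $E_l$. Using principal logarithms, put
\[
\iota_\nu=\log\frac i{2\pi c_\nu^5}-\log v_\nu-\frac{iz_\nu}{c_\nu^2}.
\]
Let $C_\iota$ be the maximum of $|\iota_1-\iota_2|$ over the discs for $v_\nu$ and $z_\nu$ in \eqref{X}. The constant in \eqref{X} is
\begin{equation}\label{s0}
s_0=B_0(x_2-x_1+1)+C_\iota+1 .
\end{equation}

\begin{proposition}\label{prop:c}
There is a continuous function $\Theta:\cX_n\to\mathbb C$ such that
\[
\fc=\kappa^2\ep^{-2}e^{\iota_2-\Xi(\xi_2)}\bigl(e^\Theta+e^{2s}\bigr),\qquad |\re\Theta|\le s_0,\qquad \ep\im\Theta=A_0+o(1).
\]
\end{proposition}

\begin{proof}
By \eqref{red},
\[
\fc=\int e^{-\Xi}\frac{W_d'}{W_s}\,dx+O(\kappa^2\ep^{-3/2}).
\]
On $J_\nu$ put $x=\xi_\nu+\ep t$ and $k=c_\nu^{-2}$. By \eqref{VB}, $\re\Xi$ is bounded on $J_\nu$, and $\Xi(x)-\Xi(\xi_\nu)=ikt+o(1)$ locally uniformly in $t$. By \eqref{Wd}, $\ep^3\kappa^{-2}|W_d'|\le C(1+|t|)^{-3}$. Hence \eqref{Wlim} gives
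\[
\int_{J_\nu}e^{-\Xi}\frac{W_d'}{W_s}\,dx=\kappa_\nu^2\ep^{-2}e^{-\Xi(\xi_\nu)}\Bigl(\frac1{c_\nu}\int_\R e^{-ikt}w_\nu'(t)\,dt+o(1)\Bigr).
\]
Since $\im z_\nu<0$, closing the contour in the lower half-plane yields
\[
\int_\R\frac{e^{-ikt}}{(t-z_\nu)^2}\,dt=-2\pi ke^{-ikz_\nu},\qquad \int_\R\frac{e^{-ikt}}{(t-\bar z_\nu)^2}\,dt=0 .
\]
Therefore
\[
\frac1{c_\nu}\int_\R e^{-ikt}w_\nu'\,dt=\frac{ik^2e^{-ikz_\nu}}{2\pi c_\nu v_\nu}=e^{\iota_\nu}.
\]
The numbers $e^{\iota_\nu-\Xi(\xi_\nu)}$ and $e^{2s}$ are bounded above and away from zero in modulus. So the identity
\[
\fc=\kappa^2\ep^{-2}\bigl(e^{\iota_1-\Xi(\xi_1)}(1+r_*)+e^{2s}e^{\iota_2-\Xi(\xi_2)}\bigr)
\]
defines a continuous function $r_*=o(1)$. We take
\[
\Theta=\Xi(\xi_2)-\Xi(\xi_1)+\iota_1-\iota_2+\log(1+r_*).
\]
The two estimates follow from \eqref{VB} and \eqref{s0}.
\end{proof}

Let $E_\nu^\pm$ denote the quantity \eqref{E} for the vortex at $q_\nu^\pm$, and put
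\[
\Sigma_\nu=\frac{E_\nu^++E_\nu^-}2,\qquad \Upsilon_\nu=\frac{E_\nu^+-E_\nu^-}{\ep\ell_\nu}.
\]

\begin{proposition}\label{prop:E}
For $j\le M$ we have $E_j=F_j(p)+O(\ep)$. For $\nu=1,2$,
\[
\Sigma_\nu=c_\nu-v_\nu+o(1),\qquad \Upsilon_\nu=W_0''(x_\nu)z_\nu-v_\nu\Lambda_1'(x_\nu)+o(1).
\]
\end{proposition}

\begin{proof}
Let $W^{\rm pt}=\sum_{l\le M+4}\gamma_lQ(\cdot,p_l)$. On the circles in \eqref{E}, we have $|W^{\rm pt}|\le C\kappa^{-2}$ and $|W-W^{\rm pt}|\le C\delta\kappa^{-4}$. Since $|\gamma_l|\ge\kappa/C$ and $\delta\le\kappa^8$, replacing $W$ by $W^{\rm pt}$ changes $E_l$ by $O(\kappa^3)$. Let $\hat F_l$ be the constant term in the Laurent series of $W^{\rm pt}$ at $p_l$. The residue theorem gives
\begin{equation}\label{Routh}
E_l=\hat F_l-\frac{i\gamma_l}{4\pi}\Lambda'(p_l)+O(\kappa^3).
\end{equation}
For $j\le M$ we have $\hat F_j=F_j(p)+O(\kappa^2)$, and the first assertion follows from \eqref{Lamp}.

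Now fix $\nu$ and set
\[
\mathcal A(\zeta)=W^{\rm pt}(\zeta)-\frac{i\kappa_\nu}{2\pi}\Bigl(\frac1{\zeta-q_\nu^+}-\frac1{\zeta-q_\nu^-}\Bigr).
\]
By \eqref{Qloc}, $\mathcal A$ is holomorphic in the disc $|\zeta-q_\nu|\le\ep c_\nu^2/4$ and equals $W_p+O(\kappa^2\ep^{-2})$ there. Recall that $W_p'(\xi_\nu)=0$. By Cauchy's estimate, on the segment from $q_\nu^-$ to $q_\nu^+$ we have
\[
\mathcal A=c_\nu+o(1),\qquad \mathcal A'=\ep W_0''(x_\nu)z_\nu+o(\ep).
\]
Also $\Lambda'(q_\nu^\pm)=\ep\Lambda_1'(x_\nu)+o(\ep)$, by \eqref{Lamp}. Since $i\kappa_\nu/(2\pi\ell_\nu)=v_\nu$, formula \eqref{Routh} becomes
\[
E_\nu^\pm=\mathcal A(q_\nu^\pm)-v_\nu\mp\frac{v_\nu\ell_\nu}2\Lambda'(q_\nu^\pm)+O(\kappa^3).
\]
Taking the sum and the difference completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fix}]
Let $\mathbf e$ be the vector with components $-\gamma_j\im E_j$ for $2\le j\le M$ and $-\gamma_j\re E_j$ for $1\le j\le M$, arranged as in $\nabla'$. By \eqref{FK} and Proposition~\ref{prop:E}, $\mathbf e=\nabla'\cK(p)+O(\ep)$. Define a continuous map $\bx\mapsto\bx^*$ by
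\begin{gather*}
\tilde\theta^*=\theta,\qquad p^*=p-\bigl((\nabla')^2\cK(p^0)\bigr)^{-1}\mathbf e,\qquad v_\nu^*=v_\nu+\Sigma_\nu,\\
z_\nu^*=z_\nu-\frac{\Upsilon_\nu-\Lambda_1'(x_\nu)\Sigma_\nu}{W_0''(x_\nu)},\qquad s^*=\frac12\re\Theta,\qquad \ep^*=\frac{\ep\im\Theta}{(2n+1)\pi},
\end{gather*}
where $\re p_1$ is left unchanged. By (A1), \eqref{z0} and Propositions~\ref{prop:c} and \ref{prop:E},
\begin{gather*}
p^*-p^0=O(|p-p^0|^2+\ep)=O(\ep),\qquad v_\nu^*=c_\nu+o(1),\qquad z_\nu^*=z_\nu^0+o(1),\\
|s^*|\le s_0/2,\qquad \ep^*=\ep_n(1+o(1)).
\end{gather*}
Together with \eqref{thetab}, this shows that $\bx^*\in\cX_n$ for large $n$. The Schauder theorem gives a fixed point.

At this point $\theta=\tilde\theta$, $\mathbf e=0$ and $\Sigma_\nu=\Upsilon_\nu=0$. Furthermore $\Theta=2s+(2n+1)\pi i$, so that $e^\Theta=-e^{2s}$ and $\fc=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
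Take $\bx$ from Theorem~\ref{th:fix}. Then $H\theta+h=T\theta=:\tau$ and $\Lambda=\tilde\Lambda$, and \eqref{red} reduces to \eqref{nek}.

\emph{Step 1: regularity.} If $\theta\in H^j_{\rm loc}$ with $j\ge1$, then \eqref{F} gives $(H\theta)'\in H^j_{\rm loc}$. The identity $\theta'=-H(H\theta)'+(1+H^2)\theta'$ and Lemma~\ref{lem:S} then give $\theta\in H^{j+1}_{\rm loc}$. Hence $\theta$ is smooth, and $\Lambda\in C^\infty(\overline D)$.

\emph{Step 2: the Bernoulli condition.} Define $Z$ by $Z'=e^\Lambda$ and $Z(-i\pi)=-i\pi$. It maps the bed into the line $Y=-\pi$. Let $Y(x)=\im Z(x)$. By \eqref{nek}, the function $\ep W^2e^{-2\tau}+2Y$ is constant on $\R$.

Put $m_0=\frac1{2\pi}\int\theta$. By \eqref{Lam}, $\Lambda(x+iy)\to\pm m_0$ as $x\to\pm\infty$ for each $y<0$. Since $\Lambda$ is bounded,
\[
Y(x)+\pi=\int_{-\pi}^0\re e^{\Lambda(x+iy)}\,dy\to\pi e^{\pm m_0}.
\]
As $W\to0$ at both ends, the two limits agree. Thus $m_0=0$, the constant is zero, and \eqref{bern} holds.

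\emph{Step 3: the fluid domain.} The kernel of $T-H$ is $\pm\frac1{2\pi}+O(e^{\mp x})$ on $\R$, for either sign. Hence $\int\theta=0$ and \eqref{thetab} give $|\tau|\le C\ep e^{-|x|}$. Together with $|\Lambda|\le C\ep$, this implies
\begin{equation}\label{Zid}
Z(\zeta)=\zeta+O(\ep)\quad\text{uniformly in }\overline D .
\end{equation}
Since $\re Z'\ge\frac12$ on the convex set $\overline D$, the map $Z$ is injective. It is proper by \eqref{Zid}, and it maps $\R$ onto the graph of a smooth function $\eta$ with $\eta'(\re Z(x))=\tan\theta(x)$. So $Z$ is a diffeomorphism of $\overline D$ onto $\overline\Omega$.

\emph{Step 4: the remaining force equation.} The function $W^2e^{-\Lambda}$ is holomorphic outside the cores and decays as $|x|\to\infty$. It is real on the bed. On the surface, by \eqref{bern},
\[
\im(W^2e^{-\Lambda})=-W^2e^{-2\tau}Y'=\ep^{-1}(Y^2)',
\]
which has integral zero. Cauchy's theorem gives $\im\sum_lI_l=0$, and hence $\im I_1=0$. Since $\re E_1=0$, this reads
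\[
\gamma_1\,\im E_1\,\re e^{-\Lambda(p_1)}=0 .
\]
Therefore $E_1=0$, and all the $I_l$ vanish.

\emph{Step 5: conclusion.} Let $\Psi=\sqrt{g\ep}\,\psi\circ Z^{-1}$. By Proposition~\ref{prop:core}, in each core $\Delta\Psi$ is a smooth function of $\Psi$ of one sign. It vanishes near the boundaries of the cores and outside them. Together with \eqref{bern}, this shows that $\Psi$ solves \eqref{stream}.

By Lemma~\ref{lem:W} and $p=p^0+O(\ep)$, we have $W=W_0(1+O(\ep))$ on $\R$. Now \eqref{profile} follows from \eqref{bern}, \eqref{Zid} and the boundedness of $W_0'/W_0$. The decay of $\eta'$ follows from \eqref{thetab}, and that of $\mathbf u$ from \eqref{Q}. In particular the energy is finite. The description of the cores follows from \eqref{psi}, \eqref{Zid} and the conformal invariance of circulation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the admissible configuration of Proposition~\ref{prop:three}, with $a=a_*$ and $b>a_*$. We claim that the waves of Theorem~\ref{general} are asymmetric for large $n$.

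Otherwise a subsequence of the profiles is even about points $X_n$. These points are bounded, by \eqref{profile} and because $W_0$ is positive and decays. So $W_0$ is even about a limit point. By analytic continuation, the set $\{p_1^0,p_2^0,p_3^0\}$ of poles of $W_0$ in $D$ is then symmetric about a vertical line. This is impossible, since $a\ne b$.

Admissibility is preserved by horizontal translations and by multiplying all the strengths by a positive number. We translate by $-b$ and multiply by $\sinh a$. The third vortex then has strength one and lies at $-i\pi/2$. The other two have strengths $\sinh a/\sinh b$ and $-\sinh a/\sinh(a+b)$. As $b\to\infty$ these tend to zero, and $W_0\to\frac1{2\pi}\sech x$ uniformly on $\R$. Choosing $b\to\infty$, and for each $b$ a sufficiently large $n$, we obtain (i)--(iii).
\end{proof}

\appendix

\section{Smooth vortex cores}

The replacement of point vortices by steady cores has a long history; see \cite{Tur,SV,CLW}. We need a version with smooth vorticity and continuous dependence on a conformal factor, and we include the proof.

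\begin{proposition}\label{prop:core}
Let $\cX$ be a compact metric space and $r>0$. Suppose that finitely many points $p_l\in D$, nonzero real numbers $\gamma_l$, and a holomorphic function $\tilde\Lambda$ on $D$ depend continuously on $\bx\in\cX$, the last one locally uniformly. Suppose that the discs $\overline{B_r(p_l)}$ are disjoint and lie in $D$.

For every sufficiently small $\delta>0$ there are $\sigma_l\in C_c^\infty(B_2)$, continuous in $\bx$ in the supremum norm and bounded by an absolute constant, with $\int\sigma_l=1$ and the following property. Let
\[
\psi=\sum_l\gamma_l\int G(\cdot,p_l+\delta t)\sigma_l(t)\,dt,\qquad W=-2i\partial_\zeta\psi .
\]
If $\oint_{|\zeta-p_l|=r}W^2e^{-\tilde\Lambda}d\zeta=0$, then $\sigma_l\ge0$, and $-\Delta\psi=|e^{\tilde\Lambda}|^2f_l(\psi)$ in $B_{2\delta}(p_l)$ for a smooth function $f_l$.
\end{proposition}

\subsection{The radial profile}
Let $f(u)=e^{-1/u}$ for $u>0$ and $f(u)=0$ for $u\le0$, and let $F(u)=\int_0^uf$. For $\mu>0$, let $U_\mu$ be the radial solution of $-\Delta U=f(U)$ in $\R^2$ with $U_\mu(0)=\mu$. It decreases strictly and vanishes at some radius. Beyond this radius it equals $-\frac{\mathfrak m(\mu)}{2\pi}\log|t|$ plus a constant, where $\mathfrak m(\mu)=\int f(U_\mu)>0$ is a smooth function of $\mu$.

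The Pohozaev identity and the monotonicity of $f$ give
\[
\mathfrak m(\mu)^2=8\pi\int F(U_\mu)\le8\pi\mu\,\mathfrak m(\mu).
\]
So $\mathfrak m(\mu)\to0$ as $\mu\to0$, and there is $\mu$ with $\mathfrak m'(\mu)\ne0$. For this $\mu$, the radial solution $\partial_\mu U_\mu$ of the linearized equation is unbounded. After rescaling $t$, $U_\mu$ and $f$, we obtain $U$ with
\[
-\Delta U=f(U),\qquad \int f(U)=1,\qquad U=-\frac1{2\pi}\log|t|\quad\text{for }|t|\ge1 .
\]

\begin{lemma}\label{lem:nd}
Every bounded solution of $-\Delta v=f'(U)v$ in $\R^2$ is a linear combination of $\partial_1U$ and $\partial_2U$.
\end{lemma}

\begin{proof}
Expand $v$ in angular modes $v_j(\varrho)$, $\varrho=|t|$. In each mode, the solution that is regular at the origin is unique up to a factor. For $j=0$ it is unbounded, so $v_0=0$. For $j=1$ it is $\phi=-U'>0$. For $j\ge2$, the quotient $w=v_j/\phi$ tends to zero at $0$ and at $\infty$, and satisfies
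\[
(\varrho\phi^2w')'=(j^2-1)\phi^2w/\varrho .
\]
By the maximum principle, $w=0$.
\end{proof}

\subsection{Solvability}
\begin{proof}[Proof of Proposition~\ref{prop:core}]
Fix a nonzero radial function $\chi_*\ge0$ in $C_c^\infty(B_1)$. We solve for $\sigma_l\in C(\overline{B_2})$, $b_l\in\R$ and $\beta_l\in\R^2$ the system
\begin{equation}\label{core}
\sigma_l=\bigl|e^{\tilde\Lambda(p_l+\delta t)-\tilde\Lambda(p_l)}\bigr|^2f(u_l)+(\beta_l\cdot t)\chi_*,\qquad \int\sigma_l=1,\qquad \int t\,\sigma_l=0,
\end{equation}
where
\[
u_l(t)=\gamma_l^{-1}\bigl(\psi(p_l+\delta t)-\psi(p_l)\bigr)+b_l .
\]
Let $\mathcal I$ be the convolution with $-\frac1{2\pi}\log|t|$. Then
\[
u_l=\mathcal I\sigma_l-\mathcal I\sigma_l(0)+b_l+K_l^\delta\sigma,
\]
where $K_l^\delta$ is linear in $\sigma=(\sigma_l)_l$, is continuous in $(\delta,\bx)$, and has norm $O(\delta)$ as an operator into $C^1(\overline{B_2})$. At $\delta=0$ the system decouples and does not depend on $\bx$. It is solved by $\sigma_l=f(U)$, $b_l=U(0)$, $\beta_l=0$.

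The linearization at this solution is a compact perturbation of the identity. Let $(\dot\sigma,\dot b,\dot\beta)$ be in its kernel, and put $v=\mathcal I\dot\sigma-\mathcal I\dot\sigma(0)+\dot b$. Since $\int\dot\sigma=0$, the function $v$ is bounded and $\nabla v=O(|t|^{-2})$. Also
\[
-\Delta v-f'(U)v=(\dot\beta\cdot t)\chi_* \quad\text{in }\R^2 .
\]
Testing with $\nabla U$ gives $\dot\beta\int|t|\chi_*U'=0$, so $\dot\beta=0$. By Lemma~\ref{lem:nd}, $\dot\sigma=-\Delta v$ is a directional derivative of $f(U)$. The condition $\int t\dot\sigma=0$ forces $\dot\sigma=0$ and $v=0$, and then $\dot b=0$. Thus the linearization is invertible.

The implicit function theorem gives a solution of \eqref{core} for small $\delta$, continuous in $\bx$. As $\delta\to0$, we have $\sigma_l\to f(U)$ in $C^0$ and $u_l\to U$ in $C^1$, uniformly in $\bx$. In particular $u_l<0$ for $\frac32\le|t|\le2$. So $\sigma_l$ has compact support in $B_2$, and it is smooth by elliptic regularity. In $B_{2\delta}(p_l)$, with $\zeta=p_l+\delta t$,
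\begin{equation}\label{core2}
-\Delta\psi=|e^{\tilde\Lambda}|^2f_l(\psi)+\gamma_l\delta^{-2}(\beta_l\cdot t)\chi_*(t).
\end{equation}
Here $f_l(\psi)=\gamma_l\delta^{-2}|e^{-\tilde\Lambda(p_l)}|^2f(u_l)$, and it has a primitive $\mathsf F_l$ such that $\mathsf F_l(\psi)$ vanishes near $\partial B_{2\delta}(p_l)$.

It remains to show that $\beta_l=0$ when the contour integral vanishes. Since $\partial_{\bar\zeta}W^2=-2\psi_\zeta\Delta\psi$, Stokes' theorem gives
\[
\oint_{|\zeta-p_l|=r}W^2e^{-\tilde\Lambda}d\zeta=4i\int_{B_{2\delta}(p_l)}\psi_\zeta(-\Delta\psi)e^{-\tilde\Lambda}\,dx\,dy .
\]
The first term in \eqref{core2} contributes the integral of $\partial_\zeta\bigl(\overline{e^{\tilde\Lambda}}\,\mathsf F_l(\psi)\bigr)$, which is zero. Identifying $\beta_l$ with a complex number, the second term contributes
\[
i\gamma_l^2\delta^{-1}e^{-\tilde\Lambda(p_l)}\Bigl(\overline{\beta_l}\int|t|\chi_*U'\,dt+o(1)|\beta_l|\Bigr)
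\]
as $\delta\to0$, uniformly in $\bx$. For small $\delta$, this vanishes only if $\beta_l=0$. In that case $\sigma_l\ge0$ by \eqref{core}.
\end{proof}

\section{Critical points of the Kirchhoff-Routh function}

We use the equilibria of three vortices found by Wang, Yan and Zhou \cite[Appendix~B]{WYZ}, who prescribe the positions and solve for the strengths. For the strip they verify nondegeneracy when the gaps are small. We need large gaps, together with information on the surface speed.

For $a,b>0$, let
\begin{equation}\label{three}
p^0=\Bigl(-a-\frac{i\pi}2,\,-\frac{i\pi}2,\,b-\frac{i\pi}2\Bigr),\qquad
\gamma=\Bigl(\frac1{\sinh b},\,-\frac1{\sinh(a+b)},\,\frac1{\sinh a}\Bigr).
\end{equation}

\begin{proposition}\label{prop:three}
The configuration \eqref{three} satisfies (A1) and (A2) for all $a,b>0$. There is $a_*>0$ such that it also satisfies (A3) whenever $a,b\ge a_*$.
\end{proposition}

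\begin{proof}
\emph{Proof of (A1).} Let $r_{jl}=\re(p_j^0-p_l^0)$. By \eqref{Q} and \eqref{FK},
\[
F_j(p^0)=\frac i{2\pi}\sum_{l\ne j}\frac{\gamma_l}{\sinh r_{jl}}=0 .
\]
Since $\cK$ is even under reflection in the line $y=-\pi/2$, its Hessian splits into a horizontal and a vertical block.

Let $\alpha$ and $\beta$ be the variations of the two gaps. They are coordinates for the horizontal variables when $\re p_1$ is fixed. On the line $y=-\pi/2$, the second derivative of $G$ with respect to the distance $r$ is $\cosh r/(2\pi\sinh^2r)$. So the horizontal quadratic term of $\cK$ is
\[
-\frac{\gamma_1\gamma_2\gamma_3}{4\pi}\bigl(\coth(a+b)\,(\alpha+\beta)^2-\coth a\;\alpha^2-\coth b\;\beta^2\bigr).
\]
The form in parentheses has determinant
\[
\coth a\coth b-\coth(a+b)(\coth a+\coth b)=-1 .
\]

For vertical displacements $y_j$, formula \eqref{green} gives the quadratic term
\[
-\frac1{8\pi}\Bigl(\sum_j\gamma_j^2y_j^2+\sum_{j<l}\gamma_j\gamma_l\frac{2\cosh r_{jl}\,(y_j^2+y_l^2)-4y_jy_l}{\sinh^2r_{jl}}\Bigr).
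\]
Put $w_j=\gamma_jy_j$ and
\[
\mathbf d=\Bigl(\frac{|\gamma_2|\gamma_3}{\gamma_1},\frac{\gamma_1\gamma_3}{|\gamma_2|},\frac{\gamma_1|\gamma_2|}{\gamma_3}\Bigr)
=\bigl(\coth a-\coth(a+b),\ \coth a+\coth b,\ \coth b-\coth(a+b)\bigr).
\]
The components of $\mathbf d$ satisfy
\[
\mathbf d_j\mathbf d_l=\frac1{\sinh^2r_{jl}}\quad(j\ne l),\qquad
\frac1{\gamma_j}\sum_{l\ne j}\frac{\gamma_l\cosh r_{jl}}{\sinh^2r_{jl}}=-\mathbf d_j^2 .
\]
So the vertical term equals $-\frac1{8\pi}\bigl(|w|^2-2(\mathbf d\cdot w)^2\bigr)$. It is degenerate only if $2|\mathbf d|^2=1$, whereas $\mathbf d_2>2$. This proves (A1).

\emph{Proof of (A2).} Let $P_1=\gamma_1\sech(x+a)$ and $P_3=\gamma_3\sech(x-b)$. The identity
\[
\sinh(a+b)\cosh x=\sinh b\,\cosh(x+a)+\sinh a\,\cosh(x-b)
\]
says that $|\gamma_2|\sech x=P_1P_3/(P_1+P_3)$. Hence
\[
2\pi W_0=P_1+P_3-\frac{P_1P_3}{P_1+P_3}\ge\frac34(P_1+P_3),
\]
which gives (A2).

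\emph{Proof of (A3).} We have
\[
\frac{2\pi}{\gamma_1}W_0(t-a)=\sech t-\frac{\sinh b}{\sinh(a+b)}\sech(t-a)+\frac{\sinh b}{\sinh a}\sech(t-a-b).
\]
As $a\to\infty$, the last two terms tend to zero in $C^2([-1,1])$, uniformly in $b>0$. So $W_0$ has a nondegenerate maximum in $(-a-1,-a+1)$ when $a$ is large. In the same way, it has one in $(b-1,b+1)$ when $b$ is large.
\end{proof}

\end{document}
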